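\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}

\title{Optimal bounds for Lyapunov exponents of quadratic differentials and the Arakelov inequality for Teichm\"uller curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\lambda_1\geq\cdots\geq\lambda_g\geq0$ be the Lyapunov exponents of the Hodge bundle for an ergodic $\mathrm{SL}_2(\R)$-invariant probability measure on a stratum of holomorphic quadratic differentials of genus $g\geq3$. We prove that their sum is at most $2g/3$, and that the constant $2/3$ is optimal. For Teichm\"uller curves, equality occurs in genus $3$, $5$, $6$ and $9$, and never in genus $g\geq11$. As an application, we find the best constant in the Arakelov inequality for Teichm\"uller curves, and we improve the Szpiro inequality for them.
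\end{abstract}

\section{Introduction and main results}

The Arakelov inequality bounds the degree of the Hodge bundle of a family of curves by the topology of the base. It is never an equality in genus at least two, and one would like to know the best constant in it. The first aim of this paper is to find this constant for Teichm\"uller curves. On such a curve the degree is a sum of Lyapunov exponents. The second aim is to bound these exponents for all invariant measures, whether or not they are limits of Teichm\"uller curves.

Let $f:X\to B$ be a relatively minimal, non-isotrivial, semistable family of complex curves of genus $g\geq2$ over a smooth projective curve. Let $s$ be the number of singular fibers, and let $U\subset B$ be the set of regular values. Put
$$
d=2g(B)-2+s,\qquad \chi_f=\deg f_*\omega_{X/B},\qquad K_f^2=\omega_{X/B}^2 .
$$
The number of nodes in the fibers is $e_f=12\chi_f-K_f^2$. The strict Arakelov inequality \cite{Tan95}, \cite{Liu} and the Szpiro inequality \cite{Be} read
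\begin{equation}\label{classical}
\chi_f<\frac g2\,d,\qquad e_f<(4g+2)\,d .
\end{equation}
See \cite{VZ} and \cite{HLZ} for further results on strictness.

We call $f$ a {\it Teichm\"uller family} if the universal cover of $U$ is mapped isomorphically onto the Teichm\"uller disk of a holomorphic quadratic differential $q$. The image of $U$ in $\mathcal M_g$ is then a Teichm\"uller curve. By work of M\"oller, Hu--Zuo and Hu--L\"u--Zuo (see \cite{HLZ}), these are exactly the families for which some $f_*\omega_{X/B}^{\otimes m}$ has a line subbundle of the largest possible degree $md/2$.

More generally, let $\nu$ be an ergodic $\mathrm{SL}_2(\R)$-invariant probability measure on the space of unit area holomorphic quadratic differentials with zeros of orders $k_1,\dots,k_n$, where $\sum k_i=4g-4$. Squares of abelian differentials are allowed. Denote by $\lambda_1\geq\cdots\geq\lambda_g\geq0$ the non-negative half of the Lyapunov spectrum of the Teichm\"uller flow on the first homology of the curve. These exponents are written $\lambda_i^+$ in \cite{EKZ}. Put
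$$
L=\lambda_1+\cdots+\lambda_g .
$$
The following facts are known.
\begin{enumerate}
\item {\it Kontsevich's formula}: $L=2\chi_f/d$ for a Teichm\"uller family (see \cite{EKZ}, \cite{CM}).
\item {\it Yu--Zuo's bound} \cite{YZ}: $L\leq(g+1)/2$ for a Teichm\"uller curve generated by an abelian differential.
\item {\it Double covers}: if $q$ is not a square, one can apply Yu--Zuo's bound to the curve of $\sqrt q$ and use \cite[Theorem 2]{EKZ}. For a Teichm\"uller curve with simple zeros this gives $L\leq(5g-2)/6$.
\end{enumerate}

To a zero of order $k$ we attach the {\it weights} $2j/(k+2)$, $j=1,2,\dots$. List the weights of all $n$ zeros together, with repetitions, as
$$
a_1\leq a_2\leq a_3\leq\cdots .
$$

\begin{theorem}\label{T1}
For every $\nu$ and every $h$ with $1\leq h\leq g$,
$$
\lambda_{g-h+1}+\cdots+\lambda_g\leq a_1+a_3+\cdots+a_{2h-1}.
$$
\end{theorem}

The idea of filtering one-forms by their vanishing at the zeros and applying Clifford's theorem is due to Yu and Zuo \cite{YZ}. For Teichm\"uller curves generated by abelian differentials, Theorem \ref{T1} follows from their work combined with \cite{EKMZ}. That argument compares degrees of vector bundles on a complete curve. Here we work on a single Teichm\"uller disk, and we replace degrees by Privalov's uniqueness theorem. So the orbits need not be closed.

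\begin{theorem}\label{T2}
The following inequalities hold for every $\nu$.
\begin{enumerate}
\item[$1)$] $\displaystyle L\leq\frac{g+1}2+\frac18\sum_{k_i\ \mathrm{odd}}\frac1{k_i+2}$. In particular, $L\leq(g+1)/2$ for every invariant measure on a stratum of abelian differentials.
\item[$2)$] If $g\geq3$, then $L\leq 2g/3$. If $g\geq4$ and equality holds, then all the zeros are simple.
\end{enumerate}
\end{theorem}

The condition $g\geq3$ is necessary, since $L=3/2$ for abelian differentials of genus $2$ with two zeros. The next theorem shows that the constant $2/3$ cannot be lowered.

\begin{theorem}\label{T3}
{\rm 1)} For $g=3,5,6$ and $9$, there is a Teichm\"uller family over $\PP^1$ with five singular fibers and $L=2g/3$.

{\rm 2)} If $g\geq11$, then $L<2g/3$ for every Teichm\"uller family.
\end{theorem}

Yu--Zuo's bound does not extend to quadratic differentials, even in large genus.

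\begin{theorem}\label{T4}
For every $g\equiv9\pmod{12}$, there is a Teichm\"uller family of genus $g$ with $L=(g+3)/2$.
\end{theorem}

As an application, we sharpen both inequalities in \eqref{classical}.

\begin{corollary}\label{C}
Let $f$ be a Teichm\"uller family.

{\rm 1) (Arakelov inequality)} If $g\geq3$, then $\chi_f\leq\frac g3\,d$. Equality occurs for $g=3,5,6,9$.

{\rm 2) (Szpiro inequality)} If $g\geq6$, then $e_f\leq\frac{7g+5}3\,d$. Equality occurs for $g=6,9$.
\end{corollary}

Thus $1/3$ is the least constant $c$ such that $\chi_f\leq cgd$ for all Teichm\"uller families of genus $g\geq3$. We do not determine the best constant for arbitrary semistable families, nor the best bound in each fixed large genus. See the questions at the end.

\section{The Teichm\"uller disk of a quadratic differential}

\subsection{The family over the disk}\label{disk}

Let $q$ be a holomorphic quadratic differential of area one on a curve $S$. Away from the zeros, write $q=d\zeta^2$. For $z$ in the unit disk $\Delta$, the charts
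$$
\zeta_z=\zeta+z\bar\zeta
$$
define a complex structure $S_z$ on $S$ and a quadratic differential $d\zeta_z^2$ of area $1-|z|^2$. Near a zero of order $k$, choose a coordinate $\eta$ with $\zeta=\eta^{(k+2)/2}$. The function $\bar\zeta/\zeta$ is single-valued, and
$$
\eta_z=\eta\,(1+z\bar\zeta/\zeta)^{2/(k+2)}
$$
is a coordinate on $S_z$ with $\zeta_z=\eta_z^{(k+2)/2}$. The charts $(\zeta_z,z)$ and $(\eta_z,z)$ make the curves $S_z$ into a holomorphic family over $\Delta$.

Write $z=e^{i\theta}\tanh r$. For fixed $\theta$, the curves $S_z$ run along the Teichm\"uller geodesic of $e^{-i\theta}q$, and $r$ is the time. Denote by $\ell(z)$ the length of a shortest saddle connection on $S_z$, after rescaling to area one.

\subsection{Hodge norms}

On $H^0(K_{S_z})$ we use the norm $\|\omega\|^2=\frac i2\int\omega\wedge\bar\omega$. A class $A\in H_1(S,\R)$ is a linear form on this space, and its norm is the Hodge norm $\|A\|_z$. The imaginary part of the Hermitian product of two real classes is a fixed multiple of their intersection number. Hence, for a Lagrangian subspace $\Lambda\subset H_1(S,\R)$, integration gives an isometry
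\begin{equation}\label{isom}
\Lambda\otimes\C\ \cong\ H^0(K_{S_z})^* .
\end{equation}

If $z$ moves by a Teichm\"uller distance $R$, then $\ell(z)$ and $\|A\|_z$ change by factors at most $e^R$. A Stolz angle at $e^{i\theta}$ stays within bounded distance of the radius. So the exponential growth rates of these quantities along the radius are also their growth rates in every Stolz angle.

Given a basis $A_1,\dots,A_g$ of $\Lambda$, let $\omega_1(z),\dots,\omega_g(z)$ be the dual basis of $H^0(K_{S_z})$. It depends holomorphically on $z$. For $I\subset\{1,\dots,g\}$, put $\omega_I=\bigwedge_{i\in I}\omega_i$ and $A_I=\bigwedge_{i\in I}A_i$.

\begin{lemma}\label{Osel}
Given $\nu$, one can choose $(S,q)$ in the stratum, a Lagrangian $\Lambda$ and a basis of $\Lambda$ with the following property. For almost every $\theta$, as $z\to e^{i\theta}$ in any Stolz angle,
$$
\log\ell(z)=o(r),\qquad
\log\|\omega_I(z)\|=-(\lambda_{g-h+1}+\cdots+\lambda_g)\,r+o(r)
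$$
for all $h$ and all $I$ with $|I|=h$.
\end{lemma}

\begin{proof}
The function $\log\ell$ has bounded increments along the flow. By Birkhoff's theorem, $r^{-1}\log\ell$ converges along almost every orbit, and by recurrence the limit is $0$. The measure $\nu$ is ergodic for the flow and invariant under rotations. By Fubini's theorem, we can choose $(S,q)$ such that this limit and the conclusion of Oseledets' theorem hold for almost every $\theta$.

Fix such a $\theta$. Let $F_{<0}\subset F_{\leq0}\subset H_1(S,\R)$ be the spaces of classes with negative and with non-positive exponent. They are the orthogonal complements of each other for the intersection form. Almost every Lagrangian $\Lambda$ satisfies $\Lambda\cap F_{<0}=0$, and hence $\Lambda+F_{\leq0}=H_1(S,\R)$. The exponents of the filtration induced on $\Lambda$ are then $\lambda_1,\dots,\lambda_g$. For almost every basis of such a $\Lambda$, we get
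$$
\log\|A_J\|_z=(\lambda_1+\cdots+\lambda_{|J|})\,r+o(r)\qquad\text{for all }J .
$$
By Fubini's theorem again, one choice of $\Lambda$ and of its basis works for almost every $\theta$. Finally, \eqref{isom} gives $\|\omega_I\|=\|A_J\|_z/\|A_1\wedge\cdots\wedge A_g\|_z$, where $J$ is the complement of $I$.
\end{proof}

\subsection{Invariants of a Teichm\"uller family}

Let $f$ be a Teichm\"uller family. A finite base change which is \'etale over $U$ multiplies $d$, $\chi_f$, $K_f^2$ and $e_f$ by its degree. After such a base change, the zeros of the quadratic differentials form sections $Z_1,\dots,Z_n$. By \cite[\S4]{CM},
\begin{equation}\label{CM}
\omega_{X/B}\cdot Z_i=\frac d{k_i+2},\qquad
K_f^2=\frac d4\sum_i\frac{k_i(k_i+4)}{k_i+2}
=d\Big(g-1+\sum_i\frac{k_i}{2(k_i+2)}\Big).
\end{equation}

\section{Local invariants of a zero}

\subsection{Taylor coefficients and their weights}

At a zero $p$ of order $k$, expand a form $\omega\in H^0(K_{S_z})$ as
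$$
\omega=\sum_{j\geq1}c_{p,j}(\omega)\,\eta_z^{j-1}d\eta_z .
$$
Each $c_{p,j}$ is a linear form on $H^0(K_{S_z})$ which depends holomorphically on $z$. We give it the weight $2j/(k+2)$. Number all these linear forms as $c_1,c_2,\dots$, so that $c_m$ has weight $a_m$.

\begin{lemma}\label{Cauchy}
There are constants $C_m$ such that $\|c_m\|\leq C_m\big(e^r/\ell(z)\big)^{a_m}$ for all $z\in\Delta$.
\end{lemma}

\begin{proof}
Let $c_m=c_{p,j}$. In the flat metric of area one, the open disk of radius $\ell(z)/2$ around $p$ is embedded and contains no other zero. It is the disk $|\eta_z|<\rho$, where
$$
\rho^{(k+2)/2}=\frac{\ell(z)}2\sqrt{1-|z|^2}=\frac{\ell(z)}{2\cosh r}.
$$
Integrating over it, we get $\|\omega\|^2\geq\frac\pi j|c_{p,j}(\omega)|^2\rho^{2j}$. Now note that $\rho^{-j}=(2\cosh r/\ell(z))^{a_m}$.
\end{proof}

\begin{lemma}\label{Cliff}
There are indices $m_1,\dots,m_g$ with $m_i\leq2i-1$ such that $c_{m_1},\dots,c_{m_g}$ are linearly independent on $H^0(K_S)$.
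\end{lemma}

\begin{proof}
At each zero the weights increase with $j$. So the common kernel of $c_1,\dots,c_{2i-1}$ is $H^0(K_S-D)$ for an effective divisor $D$ of degree $2i-1$. If this space is nonzero, Clifford's theorem bounds its dimension by $g-i+\frac12$. Thus $c_1,\dots,c_{2i-1}$ have rank at least $i$ for every $i\leq g$, and we can choose the $m_i$ one after another.
\end{proof}

\subsection{The contribution of a zero}

Put $W=a_1+a_3+\cdots+a_{2g-1}$. Let $\varepsilon_k=1$ if $k$ is odd, and $\varepsilon_k=0$ if $k$ is even.

\begin{lemma}\label{weights}
{\rm 1)} $\displaystyle W\leq\frac{g+1}2+\sum_i\frac{\varepsilon_{k_i}}{8(k_i+2)}$.

{\rm 2)} There is a number $\tau\in[0,1]$ such that
$$
W\leq\frac{2g}3+\frac\tau3-\sum_i\beta_{k_i},
$$
where $\beta_1=\frac\tau{12}$, and $\beta_k=\frac k{24}-\frac{\varepsilon_k}{8(k+2)}$ for $k\geq2$.
\end{lemma}

\begin{proof}
The number of weights which are at most $t$ is $\sum_i\lfloor t(k_i+2)/2\rfloor$. For $t=1$ this exceeds $2g-2$, so $T:=a_{2g-1}\leq1$. For $t<T$, the number of indices $m\leq2g-2$ with $a_m>t$ equals
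$$
\sum_i\Big(\frac{k_i}2-\Big\lfloor\frac{t(k_i+2)}2\Big\rfloor\Big).
$$
Since $a_{2i-1}\leq\frac12(a_{2i-1}+a_{2i})$, we obtain
\begin{equation}\label{W}
W\leq T+\frac12\sum_{m=1}^{2g-2}a_m=T+\sum_iI_{k_i},\qquad
I_k=\frac12\int_0^T\Big(\frac k2-\Big\lfloor\frac{t(k+2)}2\Big\rfloor\Big)dt .
\end{equation}
The integrand takes the values $\frac k2,\frac k2-1,\dots$ on consecutive intervals of length $\frac2{k+2}$. Keeping the positive values only, we find
$$
I_k\leq\frac k8+\frac{\varepsilon_k}{8(k+2)} .
$$
Together with $T\leq1$, this proves 1).

Let $\tau=\max\{0,3T-2\}$, so that $T\leq\frac23+\frac\tau3$. For $k=1$ the integrand is $\frac12$ on $[0,\frac23)$ and $-\frac12$ on $[\frac23,1]$. Hence $I_1\leq\frac16-\frac\tau{12}$. So $I_k\leq\frac k6-\beta_k$ for all $k\geq1$, and 2) follows from \eqref{W}.
\end{proof}

\section{Proofs of Theorems \ref{T1} and \ref{T2}}

\subsection{A determinant on the disk}

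We use {\it Privalov's uniqueness theorem} \cite[Ch.~III]{Ko}: a holomorphic function on $\Delta$ which has non-tangential limit $0$ at every point of a subset of $\partial\Delta$ of positive measure is identically zero. No growth condition on the function is required.

\begin{proof}[Proof of Theorem \ref{T1}]
Choose $(S,q)$ and $\omega_1,\dots,\omega_g$ as in Lemma \ref{Osel}, and $m_1,\dots,m_h$ as in Lemma \ref{Cliff}. The forms $c_{m_1},\dots,c_{m_h}$ are independent at $z=0$. So there is a set $I$ of $h$ indices such that the holomorphic function
$$
\Phi(z)=\det\big(c_{m_j}(\omega_i(z))\big)_{1\leq j\leq h,\ i\in I}
$$
does not vanish at $0$. By Hadamard's inequality,
$$
|\Phi(z)|\leq\|\omega_I(z)\|\prod_{j=1}^h\|c_{m_j}\| .
$$
We have $a_{m_j}\leq a_{2j-1}$. By Lemmas \ref{Osel} and \ref{Cauchy}, for almost every $\theta$ the estimate
$$
\log|\Phi(z)|\leq\Big(\sum_{j=1}^ha_{2j-1}-\sum_{i=g-h+1}^g\lambda_i\Big)r+o(r)
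$$
holds in every Stolz angle at $e^{i\theta}$. If the coefficient of $r$ were negative, then $\Phi$ would have non-tangential limit $0$ almost everywhere. Privalov's theorem would give $\Phi\equiv0$, a contradiction.
\end{proof}

\subsection{Upper bounds on $L$}

\begin{proof}[Proof of Theorem \ref{T2}]
Theorem \ref{T1} with $h=g$ says that $L\leq W$. So 1) follows from Lemma \ref{weights}, 1). We prove 2) by means of Lemma \ref{weights}, 2).

\smallskip
{\it Case $g\geq4$}. For $k\geq2$ we have $\beta_k\geq k/30$, because $k(k+2)\geq15$ when $k\geq3$. Thus $\beta_k\geq\tau k/30$ for all $k\geq1$, and
$$
\sum_i\beta_{k_i}\geq\frac{4g-4}{30}\,\tau\geq\frac25\,\tau .
$$
This gives $W\leq2g/3$. Equality forces $\tau=0$ and $\beta_{k_i}=0$ for all $i$. Then every $k_i$ is $1$.

\smallskip
{\it Case $g=3$}. Now $\sum k_i=8$. The difference $\beta_k-\tau k/24$ is non-negative for even $k$, equal to $\tau/24$ for $k=1$, and at least $-\tau/40$ for odd $k\geq3$. The number of odd orders is even. So if exactly one order is odd and at least $3$, then there is also a simple zero. Therefore $\sum\beta_{k_i}\geq\tau/3$ and $W\leq2$, unless two of the orders are odd and at least $3$. The remaining types are $(5,3)$, $(3,3,2)$ and $(3,3,1,1)$. For these, $W$ is $\frac{12}7$, $\frac{17}{10}$ and $\frac{28}{15}$ respectively, and each is less than $2$.
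\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{C}]
Part 1) follows from Theorems \ref{T2} and \ref{T3} and the formula $L=2\chi_f/d$.

For 2), we have $e_f/d=6L-K_f^2/d$. By \eqref{CM} and Lemma \ref{weights}, 2),
$$
\frac{e_f}d\leq\frac{7g+5}3+2\tau-\sum_i\gamma_{k_i},\qquad
\gamma_k=6\beta_k+\frac k{2(k+2)}-\frac k6 .
$$
Put $b_1=\frac5{12}$, and $b_k=\frac{2k-3\varepsilon_k}{4(k+2)}$ for $k\geq2$. Then $\gamma_k\geq\tau(\frac k{12}+b_k)$ for all $k$. Since $g\geq6$,
$$
\sum_i\gamma_{k_i}\geq\tau\Big(\frac53+\sum_ib_{k_i}\Big).
$$
It remains to check that $\sum b_{k_i}\geq\frac13$. We always have $b_k\geq\frac3{20}$, which suffices if $n\geq3$. If $n\leq2$, then some $k_i\geq10$, and $b_{k_i}\geq\frac{17}{48}>\frac13$.

The families of genus $6$ and $9$ in Theorem \ref{T3} have simple zeros by Theorem \ref{T2}. So $K_f^2=\frac53(g-1)d$ and $e_f=4gd-K_f^2=\frac{7g+5}3d$.
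\end{proof}

\section{Proof of Theorem \ref{T3}}

\subsection{Pencils with five singular fibers}\label{pencils}

Consider the rational function
$$
\varphi(x)=\frac{x(x^3+8)}{4(x^3-1)} .
$$
Its zeros and poles are simple. We have $\varphi(\xi x)=\xi\varphi(x)$ when $\xi^3=1$, and
$$
\varphi(x)-1=\frac{(x^2-2x-2)^2}{4(x^3-1)} .
$$
So $\varphi$ has two double points over each cube root of unity, and no other ramification. It is therefore a Galois cover with group $V\cong(\mathbb Z/2)^2$.

For $N\geq1$, consider the pencil of curves of bidegree $(4N,4)$ on $\PP^1\times\PP^1$ given by
\begin{equation}\label{pencil}
C_t:\quad \varphi(x^N)\,\varphi(y)=t .
\end{equation}
Let $U=\{t\in\C^*: t^3\neq1\}$. This is the complement of five points in $\PP^1$.

\begin{lemma}\label{pillow}
For $t\in U$, the curve $C_t$ is smooth of genus $12N-3$. The universal cover of $U$ is mapped isomorphically onto a Teichm\"uller disk. For $t^3=1$, the curve $C_t$ is singular, and its singularities are nodes.
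\end{lemma}

\begin{proof}
Let $t\in\C^*$. The curve $C_t$ is smooth at the base points, because the zeros and poles of $\varphi(y)$ are simple. Any other singular point is a pair of critical points of $\varphi(x^N)$ and $\varphi(y)$ with values in $\C^*$. These critical points are non-degenerate, and their values are the cube roots of unity. This proves the first and the last assertion.

For $t\in U$, the map $w=\varphi(x^N)^3:C_t\to\PP^1$ is branched exactly over $0$, $1$, $t^3$ and $\infty$. All ramification indices over $1$ and $t^3$ are $2$, and those over $0$ and $\infty$ are multiples of $3$. Hence the differential
$$
\frac{dw^2}{w(w-1)(w-t^3)}
$$
pulls back to a holomorphic quadratic differential on $C_t$. The map $t\mapsto t^3$ is an unramified covering of $\PP^1\setminus\{0,1,\infty\}$. So the universal cover of $U$ is the Teichm\"uller space of the sphere with four marked points. This space is the Teichm\"uller disk of the differential above, and the affine maps which define it lift to the curves $C_t$.
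\end{proof}

\begin{example}[$g=9$]
Take $N=1$. The members $C_0$ and $C_\infty$ are reduced nodal unions of eight lines, and they meet transversally in $32$ points. Blowing up these points gives a semistable family $f:X\to\PP^1$ of genus $9$ with five singular fibers. The pencil lies in the system $|-2K|$. If $F$ is a fiber and the $E_i$ are the exceptional curves, then
\begin{equation}\label{bican}
\omega_{X/\PP^1}^{\otimes2}\cong\OO_X\Big(3F+\sum E_i\Big).
\end{equation}
In particular $f$ is relatively minimal. It is a Teichm\"uller family by Lemma \ref{pillow}. We have $d=3$ and $\chi_f=\chi(\OO_X)+g-1=g$. So $L=2g/3$.
\end{example}

\begin{example}[$g=5$ and $g=3$]
Let a subgroup $H\subset V$ of order $2$ or $4$ act diagonally on the surface $X$ above. It preserves each fiber and the function $w$. The fixed points of a non-trivial element are nodes of fibers. Near such a point, the fibration is $uv=t-t_0$ and the element acts by $(u,v)\mapsto(-u,-v)$. So the quotient is locally $u'v'=(t-t_0)^2$.

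The minimal resolution of $X/H$ is therefore a relatively minimal semistable family of genus $1+8/|H|$ with five singular fibers. The group acts freely on the smooth fibers, so the proof of Lemma \ref{pillow} shows that this is a Teichm\"uller family. The surface is rational. Again $d=3$ and $\chi_f=g$.
\end{example}

\begin{example}[$g=6$]
The Wiman--Edge pencil lies in the system $|-2K|$ on the del Pezzo surface of degree $5$. It has $20$ distinct base points and five singular members, all of which are stable curves \cite{DFL}. So $d=3$, $\chi_f=6$, and \eqref{bican} holds. Thus $f_*\omega_{X/\PP^1}^{\otimes2}$ has a line subbundle of degree $d$. By the criterion of \cite{HLZ} recalled in \S1, $f$ is a Teichm\"uller family.
\end{example}

These examples prove 1) of Theorem \ref{T3}.

\subsection{Families with $L=2g/3$}

To prove 2), suppose that $f$ is a Teichm\"uller family with $g\geq11$ and $\chi_f=gd/3$. By Theorem \ref{T2}, the zeros are simple. We may assume that they form sections $Z_1,\dots,Z_{4g-4}$. Put $E=f_*\omega_{X/B}$ and $M_i=\omega_{X/B}|_{Z_i}$, and let $e_i:E\to M_i$ be the evaluation map. By \eqref{CM}, $\deg M_i=d/3$.

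\begin{lemma}\label{flat}
The bundles $E\otimes M_1^{-1}$ and $M_i\otimes M_1^{-1}$ carry unitary flat connections on $B$ for which all the maps $e_i$ are parallel.
\end{lemma}

\begin{proof}
Each $M_i\otimes M_1^{-1}$ has degree zero, so it is unitary flat. A nonzero one-form cannot vanish at $4g-4$ points. Hence some $g$ of the maps $e_i$ embed $E$ into the direct sum of the corresponding $M_i$. Both sides have degree $gd/3$, so this is an isomorphism. Finally, every holomorphic map between unitary flat bundles on a compact curve is parallel.
\end{proof}

Over a small disk in $U$, we use a flat frame to place the canonical images $\Gamma_t$ of the fibers in one space $\PP^{g-1}$. By Lemma \ref{flat}, {\it the image $p_i$ of $Z_i$ does not depend on $t$}.

\begin{lemma}
The general fiber of $f$ is not hyperelliptic.
\end{lemma}

\begin{proof}
We first show that no fiber has a separating node. Otherwise the space of canonical forms on that fiber is a sum $W'\oplus W''$ of two nonzero subspaces, supported on the two sides of the node. Each $e_i$ vanishes on $W'$ or on $W''$. Parallel transport gives a decomposition with the same property on a smooth fiber. There a nonzero form has at most $2g-2$ zeros. So each summand vanishes at exactly $2g-2$ of the points, and has dimension one. This gives $g=2$, which is false.

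The dualizing sheaf of a stable curve without separating nodes is globally generated. Hence $P=\omega_{X/B}\otimes f^*M_1^{-1}$ is a quotient of $f^*(E\otimes M_1^{-1})$. The curvature of the quotient metric is locally the pullback of the Fubini--Study form of $\PP^{g-1}$.

Suppose that the fibers are hyperelliptic. Then the $\Gamma_t$ are rational normal curves through at least $2g-2\geq g+2$ fixed points, so they coincide. The square of the curvature form vanishes, and $P^2=0$. But \eqref{CM} gives
$$
P^2=K_f^2-2(2g-2)\frac d3=\frac{(g-1)d}3>0,
$$
a contradiction.
\end{proof}

\subsection{Linear syzygies}

We may now assume that every $\Gamma_t$ over our disk is a canonical curve. Infinitely many of them are distinct, since $f$ is not isotrivial.

Let $Y\subset\PP^{g-1}$ be a subscheme, and let $I_2(Y)$ be the space of quadrics containing it. The {\it linear syzygies} of $Y$ form the kernel of
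$$
H^0(\OO(1))\otimes I_2(Y)\longrightarrow H^0(\OO(3)).
$$
Let $R(Y)\subset I_2(Y)$ be the smallest subspace such that this kernel lies in $H^0(\OO(1))\otimes R(Y)$. Its zero scheme is the {\it second syzygy scheme} $\mathrm{Syz}_2(Y)$.

\begin{theorem}[Aprodu--Bruno--Sernesi \cite{ABS}]\label{ABS}
If a canonical curve $\Gamma$ of genus $g\geq11$ is neither trigonal nor bielliptic, then $\mathrm{Syz}_2(\Gamma)=\Gamma$.
\end{theorem}

\begin{lemma}\label{syz}
The scheme $\Sigma=\mathrm{Syz}_2(\Gamma_t)$ does not depend on $t$.
\end{lemma}

\begin{proof}
The set $Z=\{p_1,\dots,p_{4g-4}\}$ is a bicanonical divisor on $\Gamma_t$. By Noether's theorem, it is cut out on $\Gamma_t$ by a quadric $Q_t$. Hence $I_2(Z)=I_2(\Gamma_t)\oplus\C Q_t$. In a linear syzygy of $Z$, the coefficient of $Q_t$ is a linear form which vanishes on $\Gamma_t$, so it is zero. Thus $\Gamma_t$ has the same linear syzygies as the fixed set $Z$.
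\end{proof}

The scheme $\Sigma$ contains all the curves $\Gamma_t$. By Theorem \ref{ABS}, after shrinking the disk they are all trigonal or all bielliptic. In the first case $\Gamma_t$ lies on a smooth rational normal scroll $Y_t$ of degree $g-2$. In the second case it lies on the cone $Y_t$ over an elliptic normal curve of degree $g-1$.

In both cases the ideal of the surface $Y_t$ is generated by quadrics, and their syzygies are generated by linear ones. Applying this to the Koszul syzygies, we see that $R(Y_t)=I_2(Y_t)$. Since $R(Y_t)\subset R(\Gamma_t)$, we get $\Sigma\subset Y_t$. So the irreducible surfaces $Y_t$ share infinitely many curves, and they are all equal to one surface $Y$.

\smallskip
{\it The trigonal case}. Let $H$ and $G$ be the classes of a hyperplane section and a ruling of $Y$. Every $\Gamma_t$ has class $3H-(g-4)G$. Two distinct curves $\Gamma_t$ meet at all the points $p_i$, so
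$$
4g-4\leq\big(3H-(g-4)G\big)^2=3g+6 .
$$
This contradicts $g\geq11$.

\smallskip
{\it The bielliptic case}. Projection from the vertex of $Y$ maps all the curves $\Gamma_t$ onto one elliptic curve. So, after a finite base change, the family of Jacobians has a constant factor, and the pullback of $E$ has a trivial direct summand. But $E$ is a direct sum of line bundles of positive degree by the proof of Lemma \ref{flat}. This is again a contradiction.

\smallskip
Theorem \ref{T3} is proved. \hfill$\Box$

\section{Proof of Theorem \ref{T4}}

Resolve the base points of the pencil \eqref{pencil}. We get a fibration $f:X\to\PP^1$ of genus $g=12N-3$ on a rational surface, so $\chi_f=g$. For $N>1$, the fibers $F_0$ and $F_\infty$ are not semistable. All the other fibers are semistable by Lemma \ref{pillow}.

Take a semistable reduction $\tilde f$ under a base change of degree $m$ which is \'etale over $U$. By Lemma \ref{pillow}, $\tilde f$ is a Teichm\"uller family with $d=3m$. We compute its Hodge degree from the local contributions of the two fibers. By \cite{Tan10},
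$$
\frac1m\chi_{\tilde f}=\chi_f-\chi_{F_0}-\chi_{F_\infty}.
$$
For a fiber $F=\sum n_iC_i$ with simple normal crossings, Lu and Tan \cite[Theorem 4.1]{LT} proved that
\begin{equation}\label{LT}
\chi_F=\frac12\big(g-p_a(F_{\rm red})\big)-\sum_{i<j}\chi(n_i,n_j)\,C_iC_j,
\end{equation}
where
$$
\chi(a,b)=\frac1{12}\Big(\frac ab+\frac ba+\frac{\gcd(a,b)^2}{ab}-3\Big).
$$

\begin{lemma}
$\chi_{F_0}=\chi_{F_\infty}=\frac32(N-1)$.
\end{lemma}

\begin{proof}
The curve $C_0$ consists of the line $x=0$ with multiplicity $N$, of $3N$ other lines $x=\mathrm{const}$, and of four lines $y=\mathrm{const}$. All of them except the first have multiplicity one.

There are four base points on $x=0$. At each of them the pencil has the local form $x^N=tv$. Resolving it attaches to the line $x=0$ a chain of rational curves with multiplicities $N-1,N-2,\dots,1$. The other base points add no component to $F_0$. So $F_0$ has simple normal crossings and rational components. Its dual graph retracts onto the complete bipartite graph on $3N+1$ and $4$ vertices. Hence $p_a(F_{0,\rm red})=9N$.

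We have $\chi(1,1)=0$ and $\chi(j,j+1)=\frac1{6j(j+1)}-\frac1{12}$. Therefore
$$
\sum_{j=1}^{N-1}\chi(j,j+1)=-\frac1{12}\Big(N+\frac2N-3\Big)=-\chi(N,1).
$$
So in \eqref{LT} the four chains cancel the four points where $x=0$ meets the lines $y=\mathrm{const}$. We get $\chi_{F_0}=\frac12(12N-3-9N)$. The fiber $F_\infty$ has the same configuration, with $x=\infty$ in place of $x=0$.
\end{proof}

It follows that $\frac1m\chi_{\tilde f}=12N-3-3(N-1)=9N$, and
$$
L=\frac{2\chi_{\tilde f}}{3m}=6N=\frac{g+3}2 .
$$
This proves Theorem \ref{T4}. \hfill$\Box$

\bigskip\noindent
{\it Questions}: 1) Is $L=2g/3$ attained for $g=4,7,8$ or $10$?

2) Does $L\leq(g+3)/2$ hold for every invariant measure?

3) Does $\chi_f\leq gd/3$ hold for every non-isotrivial semistable family of genus $g\geq3$?

\end{document}
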